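# The rank of an elliptic curve over almost all Hilbert class fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve, and let $\psi$ be any function tending to infinity. For almost all fundamental discriminants $D<0$ satisfying the natural sign condition, the rank of $E$ over the Hilbert class field of $\mathbb Q(\sqrt D)$ is at least $|D|^{1/2}/\psi(|D|)$. This is the order of magnitude of the lower bound predicted by the Birch and Swinnerton-Dyer conjecture.

## 1. Introduction and statement of results.

### 1.1. Points over Hilbert class fields.

Fix an elliptic curve $E/\mathbb Q$ of conductor $N$. For a fundamental discriminant $D<0$, let $H_D$, $\mathrm{Cl}_D$ and $h(D)$ be the Hilbert class field, class group and class number of $K=\mathbb Q(\sqrt D)$. A Heegner point has up to $h(D)$ conjugates over $K$, and one would like to know how many are independent.

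Templier [T] proved that $\operatorname{rank}E(H_D)>|D|^{\theta}$, for a small absolute $\theta>0$ and all large $|D|$ satisfying a sign condition. His exponent, about $10^{-3}$, is the saving in Michel's subconvexity bound [Mi]. Humphries and Yang [HY] have since raised that saving to $1/64$. To approach $\theta=1/2$ in this way requires the Lindelöf hypothesis.

Michel and Venkatesh [MV] gave a conditional geometric approach, and Burungale and Tian [BT] proved qualitative results over totally real fields. Averages over $D$ were studied in [RV, RT]. They concern first moments and do not improve the exponent.

### 1.2. The sign.

Call a character $\chi$ of $\mathrm{Cl}_D$ *odd* if $L(s,E\times\chi)$ has root number $-1$. The number $h^-(D)$ of odd characters is $0$, $h(D)/2$ or $h(D)$. The hypotheses of [T] say that $h^-(D)=h(D)$. We work with the set
$$\mathcal D=\{D:\ h^-(D)>0\},$$
which has positive density. Let $r(D)$ be the number of odd $\chi$ with $L'(\frac12,E\times\chi)\ne0$. The Gross–Zagier formula gives
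$$\operatorname{rank}E(H_D)\ge r(D),$$
whereas the Birch and Swinnerton-Dyer conjecture predicts $\operatorname{rank}E(H_D)\ge h^-(D)$.

### 1.3. Main result.

**Theorem 1.** *For $0<\eta<1$,*
$$\limsup_{X\to\infty}\frac1X\#\{D\in\mathcal D:\ |D|\le X,\ r(D)<\eta\,h(D)\}\ll_E\eta^{1/12}.$$
*Consequently, if $\psi(x)\to\infty$, then all $D\in\mathcal D$ outside a set of density zero satisfy*
$$\operatorname{rank}E(H_D)\ge |D|^{1/2}/\psi(|D|).$$

For a fixed exponent below $1/2$ there are far fewer exceptions.

**Theorem 2.** *Let $0<\theta<1/2$. The number of $D$ with $|D|\le X$, $h^-(D)=h(D)$ and $\operatorname{rank}E(H_D)\le|D|^\theta$ is $O_{E,\varepsilon}(X^{1/2+\theta+\varepsilon})$.*

*Remark 1.* The exponent $1/2$ is optimal for the conjugates of a Heegner point, since $h(D)=|D|^{1/2+o(1)}$.

*Remark 2.* Theorem 2 also applies to thin sets. For instance, it gives the exponent $1/2-\varepsilon$ for almost all prime discriminants with the right sign.

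### 1.4. Class groups of large exponent.

Let $e_D$ be the exponent of $\mathrm{Cl}_D$. When it is large, we recover the predicted constant, and we can also treat individual discriminants.

**Theorem 3.** *Let $\mathcal D'\subset\mathcal D$ be a set along which $e_D=|D|^{1/2+o(1)}$. For $D\in\mathcal D'$ outside a set of density zero,*
$$\operatorname{rank}E(H_D)\ge(1-o(1))\,h^-(D).$$

**Theorem 4.** *For every sufficiently large $|D|$ with $h^-(D)=h(D)$ and $L(1,\chi_D)\ge(\log|D|)^{-1/7}$,*
$$\operatorname{rank}E(H_D)\gg_{E,\varepsilon} e_D^{1-\varepsilon}.$$

*Remark 3.* Density always means density among the integers. The Cohen–Lenstra–Gerth heuristics predict that $\mathcal D'$ can be taken to contain almost all of $\mathcal D$. No such set is known to have positive density.

*Remark 4.* The zero-free half-plane of the preprint [OAI] gives $L(1,\chi_D)\gg1/\log\log|D|$ by Littlewood's argument. This makes the hypothesis on $L(1,\chi_D)$ in Theorem 4 automatic. Our proofs do not use that preprint.

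### 1.5. Plan of the proof.

We replace subconvexity by a second moment over both $\chi$ and $D$. Averaging over $D$ turns the sum over ideal classes into a sum over all binary quadratic forms. Poisson summation and a uniform bound for additive twists then control the off-diagonal terms for sums of length $|D|$, with no logarithmic loss.

The sum representing $L'(\frac12,E\times\chi)$ already has length $|D|$, which leaves no room for a mollifier. We therefore cut it into pieces of length $|D|e^{-y}$ and give each piece its own mollifier, of length $e^{cy}$. Hölder's inequality shows that the longer pieces can cancel only a small part of the mollified mean of the shortest one.

*Remark 5.* Several ingredients have precedents.

- Petrow [Pe] exploited the concentration of a central derivative on the early terms of its series; see also [KMSS].
- Products of truncated exponentials come from Harper [Ha] and Radziwiłł–Soundararajan [RS]. They are applied to class group characters in [BBR].
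- Galois conjugation of characters, used in Theorems 3 and 4, goes back to Rohrlich [Ro].
- The appendix bounds off-diagonal terms in absolute value, as do Holowinsky [Ho] and Khayutin [Kh].

### 1.6. Open problems.

We do not prove $\operatorname{rank}E(H_D)\ge h^-(D)$, nor the exponent $1/2-\varepsilon$ for every $D$. It would also be desirable to remove the condition on $e_D$ from Theorem 3.

### 1.7. Notation.

Put $e(x)=e^{2\pi ix}$, and let $\tau$ be the divisor function. Fix $p_0\ge N$, larger than a suitable absolute constant. Let $\mathcal A$ be the set of positive integers without prime factors $\le p_0$. A star on an Euler product removes the factors at $p\le p_0$. Implied constants may depend on $E$ and $p_0$, unless they are called absolute.

We write $\mathbb E_\chi$ for the mean over the characters of $\mathrm{Cl}_D$, and
$$\|F\|^2=\frac1X\sum_{X<|D|\le2X}\mathbb E_\chi|F(D,\chi)|^2,$$
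the sum being over negative fundamental discriminants. Fix a smooth real function $\phi$, supported in $[-1,1]$, with $\sum_{n\in\mathbb Z}\phi(y-n)^2=1$.

### 1.8. Organisation.

Section 2 collects background. Section 3 deduces Theorems 1–3 from two propositions, which are proved in Sections 4 and 5. The appendix proves Theorem 4.

## 2. Background: central derivatives and the Gross–Zagier formula.

### 2.1. Ideals and forms.

An integral ideal is *primitive* if no integer $d>1$ divides it. For $D<-4$, the primitive ideals of norm $n$ in a class correspond to the pairs $\pm v$ of primitive vectors with $Q(v)=n$, where $Q$ is the associated form. Reduction theory gives three facts.

- **(F1)** A primitive principal ideal other than $(1)$ has norm at least $|D|/4$.
- **(F2)** A class contains at most one primitive ideal of norm $<\sqrt{|D|}/2$.
- **(F3)** A class contains $O(1+t/\sqrt{|D|})$ primitive ideals of norm $\le t$.

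Let $\rho_\chi(n)$ be the sum of $\chi(\mathfrak a)$ over the primitive ideals of norm $n$. It is multiplicative in $n$.

### 2.2. The functional equation.

Let $\mathfrak N$ be the conductor of $E/K$, and put $q_D=|D|\sqrt{\mathrm N\mathfrak N}/4\pi^2\asymp|D|$. For large $|D|$, the function $q_D^s\,\Gamma(s+\frac12)^2L(s,E\times\chi)$ is entire. Under $s\mapsto1-s$ it is multiplied by the root number $w(\chi)=w(1)\chi(\mathfrak N)$.

Since $\mathfrak N$ is stable under conjugation, it is an integer times a product $\mathfrak r$ of distinct ramified primes dividing $N$. Thus
$$w(\chi)=w(1)\chi(\mathfrak r).\tag{1}$$

### 2.3. The Gross–Zagier formula.

We use two consequences of [GZ], in the general form of [YZZ, Chapter 1]. *If $\chi$ is odd, then $L'(\frac12,E\times\chi)\ge0$. If this derivative is nonzero, then $\chi$ occurs in $E(H_D)\otimes\mathbb C$.*

### 2.4. Fourier coefficients.

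Let $f=\sum\lambda(n)\sqrt n\,e(nz)$ be the newform of $E$, so that $|\lambda(n)|\le\tau(n)$. Put $\nu_p=\lambda(p)^2/p$. Rankin–Selberg theory gives
$$\sum_{n\le x}\lambda(n)^2\ll x,\qquad\sum_{p\le x}\nu_p=\log\log x+O(1).\tag{2}$$

For multiplicative $F$ with $0\le F\le\tau^2$, one has $\sum_{n\le x}F(n)\ll\frac x{\log x}\exp\sum_{p\le x}\frac{F(p)}p$ by [Sh]. Hence
$$\sum_{n\le x,\ p\mid n\Rightarrow p>z}\lambda(n)^2\ll\frac x{\log z}\qquad(x\ge z\ge2).\tag{3}$$

If $G\in C^1$ is supported in $[e^{-1},e]$, then, uniformly in $\theta\in\mathbb R$ and $x>0$,
$$\sum_n\frac{\lambda(n)}{\sqrt n}G(n/x)e(n\theta)\ll\|G\|_{C^1}.\tag{4}$$
Indeed, $|f(z)|\operatorname{Im}z$ is bounded, so $\sum\lambda(n)\sqrt n\,e^{-n/x}e(n\theta)\ll x$. Now apply Fourier inversion to $G(t)e^t/t$, whose transform has $L^1$ norm $O(\|G\|_{C^1})$.

### 2.5. A formula for the derivative.

Let $X<|D|\le2X$, and put
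$$S(g)=\sum_{a\in\mathcal A}\frac{\lambda(a)\rho_\chi(a)}{\sqrt a}\,g\Big(\log\frac Xa\Big).$$
For $p>p_0$ and $\operatorname{Re}s\ge2/5$, the Euler factor of $L(s,E\times\chi)$ is
$$1+\frac{\lambda(p)\rho_\chi(p)}{p^s}+\frac{\lambda(p^2)\rho_\chi(p^2)+\lambda(p^2)+\chi_D(p)}{p^{2s}}+O(p^{-6/5}).$$
Therefore
$$L(s,E\times\chi)=U(s)\,L^*(2s,\chi_D)\,L^*(2s,\mathrm{Sym}^2f)\sum_{a\in\mathcal A}\frac{\lambda(a)\rho_\chi(a)}{a^s},$$
where $U$ is holomorphic and $|U(s)|\asymp1$ for $\operatorname{Re}s\ge2/5$, uniformly in $D$ and $\chi$. Set
$$H(u)=(q_D/X)^u\,\Gamma(1+u)^2\,U(\tfrac12+u)\,L^*(1+2u,\chi_D)\,L^*(1+2u,\mathrm{Sym}^2f).$$
For odd $\chi$, the functional equation gives
$$L'(\tfrac12,E\times\chi)=2S(W),\qquad W(y)=\frac1{2\pi i}\int_{(2)}H(u)e^{uy}\frac{du}{u^2}.\tag{5}$$
The symmetric square $L$-function is entire, has polynomial growth in vertical strips, and is nonzero at $1$. In particular $|H(0)|\asymp L(1,\chi_D)$.

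By [GS, Theorem 1], the following holds:

- **(L)** The upper density of $\{D:L(1,\chi_D)<c\}$ tends to $0$ with $c$.

Finally, put
$$K_D=\int_1^\infty\Big|\sum_{n\le t,\ n\in\mathcal A}\chi_D(n)\Big|\,t^{-9/5}\,dt.$$
Then $|L^*(s,\chi_D)|\le|s|K_D$ for $\operatorname{Re}s\ge4/5$, and
$$\|K_D\|\ll1.\tag{6}$$
To see this, consider the mean square over $D$ of the inner sum. For $t\le X^{2/3}$, extend to all integers $D$, open the square, and apply Pólya–Vinogradov in $D$ to the non-square products. This gives $O((t+t^3/X)\log2t)$. For $t>X^{2/3}$, Pólya–Vinogradov in $n$ gives $O(X\log^2X)$. Both bounds are $O(t^{3/2}\log^22t)$, and Minkowski's inequality yields (6).

## 3. Non-vanishing and rank.

### 3.1. Two propositions.

Let $\mathcal Z_D$ be the set of odd $\chi$ with $L'(\frac12,E\times\chi)=0$. Put
$$s_D=p_0^{-1/2}+\sum_{p\mid D,\ p>p_0}\frac1p.$$

**Proposition 1.** *Let $\delta>0$ be small, let $X$ be large in terms of $E,p_0,\delta$, and put $\Delta=(\delta^{-1}\log X)^{1/2}$. There are sums*
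$$Y=\sum_{n\in\mathcal A,\ n\le X^{1-\delta/2}}c_D(n)\rho_\chi(n)$$
*and a set $\mathcal G$, containing all but $O(\delta X)$ of the $D$ with $X<|D|\le2X$, with the following properties. The implied constants are independent of $\delta$.*

**(i)** $\|Y\|\ll\delta^{-1/2}\Delta$.

**(ii)** $c_D(1)\gg\Delta(\log\frac1\delta)^{-1/2}$ *for $D\in\mathcal G$.*

**(iii)** $X^{-1}\sum_{D\in\mathcal G}\mathbb E_\chi(|Y|1_{\mathcal Z_D})\ll\delta^{1/10}\Delta$.

**(iv)** *For primitive $\mathfrak a$, one has $c_D(\mathrm N\mathfrak a)\ll_\varepsilon X^\varepsilon(\mathrm N\mathfrak a)^{-1/2}$. For each fixed $j\ge1$ there is $\gamma=\gamma(\delta,j)\in(0,\delta)$ such that, if $X$ is large and $s_D\le1$,*
$$\sum_{\mathfrak a\text{ primitive},\ 1<\mathrm N\mathfrak a\le X^\gamma}|c_D(\mathrm N\mathfrak a)|^2\le C_0(s_D+2^{-j})\,c_D(1)^2,$$
*where $C_0\ge1$ is absolute.*

**Proposition 2.** *One has $\|L'(\frac12,E\times\chi)1_{\chi\text{ odd}}\|\ll_\varepsilon X^\varepsilon$.*

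### 3.2. Proof of Theorem 1.

Let $D\in\mathcal D\cap\mathcal G$. By (F1), $\mathbb E_\chi Y=c_D(1)$, and $\mathbb E_\chi(Y\chi(\mathfrak r))=0$ if $\mathfrak r\ne(1)$. So (1) and Cauchy–Schwarz give
$$\tfrac12c_D(1)\le\mathbb E_\chi(Y1_{\chi\text{ odd}})\le\mathbb E_\chi(|Y|1_{\mathcal Z_D})+\Big(\frac{r(D)}{h(D)}\,\mathbb E_\chi|Y|^2\Big)^{1/2}.$$
If $r(D)<\eta h(D)$, then either $\mathbb E_\chi(|Y|1_{\mathcal Z_D})\ge c_D(1)/4$ or $\mathbb E_\chi|Y|^2\ge c_D(1)^2/(16\eta)$.

By (i)–(iii) and Markov's inequality, the number of $D\in\mathcal D$ with $X<|D|\le2X$ and $r(D)<\eta h(D)$ is
$$\ll X\Big(\delta+\delta^{1/10}\big(\log\tfrac1\delta\big)^{1/2}+\eta\,\delta^{-1}\log\tfrac1\delta\Big).$$
We may assume that $\eta$ is small. Take $\delta=\eta^{10/11}$ and sum over dyadic ranges. The second assertion follows from (L) and the class number formula. ∎

### 3.3. Proof of Theorem 2.

Templier [T, §3.3] proves that $\mathbb E_\chi L'(\frac12,E\times\chi)\gg_\varepsilon|D|^{-\varepsilon}$ for all large $|D|$ with $h^-(D)=h(D)$. If also $r(D)\le|D|^\theta$, then Cauchy–Schwarz and Siegel's bound give
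$$\mathbb E_\chi|L'(\tfrac12,E\times\chi)|^2\gg|D|^{1/2-\theta-3\varepsilon}.$$
Proposition 2 and Markov's inequality finish the proof. ∎

### 3.4. Proof of Theorem 3.

Let $D\in\mathcal D'\cap\mathcal G$. Let $\mathcal Z'\subset\mathcal Z_D$ be the set of odd characters that do not occur in $E(H_D)\otimes\mathbb C$. Put $\zeta_D=|\mathcal Z'|/h(D)$, and $F(\mathcal C)=\mathbb E_\chi(1_{\mathcal Z'}\chi(\mathcal C))$ for $\mathcal C\in\mathrm{Cl}_D$. Then
$$F(1)=\sum_{\mathcal C}|F(\mathcal C)|^2=\zeta_D.$$

The representation $E(H_D)\otimes\mathbb C$ is defined over $\mathbb Q$. Together with (1), this shows that $\mathcal Z'$ is a union of full sets of generators of cyclic subgroups. By Möbius inversion, the indicator of each such set is a signed sum of at most $\tau(e_D)$ indicators of subgroups. The Fourier transform of each of the latter has $\ell^1$ norm $1$.

For $n\mid e_D$, at most $nh(D)/e_D$ characters have order $n$. So there are $X^{o(1)}h(D)/e_D=X^{o(1)}$ cyclic subgroups, and
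$$\sum_{\mathcal C}|F(\mathcal C)|\le X^{o(1)}.$$

Fix $j$, and consider the sum over primitive ideals
$$\mathbb E_\chi(Y1_{\mathcal Z'})=\sum_{\mathfrak a}c_D(\mathrm N\mathfrak a)F(\mathfrak a).$$
The unit ideal contributes $\zeta_Dc_D(1)$. By (iv) and (F3), the ideals of norm $>X^\gamma$ contribute
$$\ll X^{o(1)}(X^{-\gamma/2}+X^{-\delta/4})=o(1).$$
The remaining ideals lie in distinct classes by (F2). If $s_D\le1$, Cauchy–Schwarz and (iv) bound their contribution by $(C_0\zeta_D(s_D+2^{-j}))^{1/2}c_D(1)$. It follows that
$$\zeta_D\le\frac{2\,\mathbb E_\chi(|Y|1_{\mathcal Z_D})}{c_D(1)}+C_0(s_D+2^{-j})+o(1),$$
and this is trivial if $s_D>1$.

By (ii) and (iii), we obtain
$$\limsup_{X\to\infty}\frac1X\sum_{D\in\mathcal D',\ X<|D|\le2X}\zeta_D\le O_{E,p_0}(\delta^{1/11})+O(p_0^{-1/2}+2^{-j}),$$
where the last constant is absolute. Let $j\to\infty$, then $\delta\to0$, then $p_0\to\infty$. The left side is therefore zero. Since $\operatorname{rank}E(H_D)\ge h^-(D)-\zeta_Dh(D)$, the theorem follows. ∎

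## 4. A mean value estimate.

### 4.1. Pairs of values of a binary form.

Fix a smooth $\Omega\ge0$, supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. For a finite sequence $\alpha$, put $\|\alpha\|_*=\sup_\theta|\sum\alpha(n)e(n\theta)|$. Let $D_Q$ be the discriminant of an integral binary quadratic form $Q$.

**Lemma 1.** *Let $\alpha_i$ be supported in $[R_i,10R_i]$ for $i=1,2$, and put $R=\sqrt{R_1R_2}$. Let $\iota$ be $q$-periodic with $|\iota|\le1$. Then*
$$\sum_{k\ge1}\sum_{\substack{0\le t<k\\(t,k)=1}}\sum_Q\Omega\Big(\frac{-D_Q}X\Big)\iota(D_Q)\,\alpha_1(Q(1,0))\,\alpha_2(Q(t,k))\ll q^3\Big(R+\frac{R^2}X\Big)\|\alpha_1\|_*\|\alpha_2\|_*.$$

*Proof.* Fix $k,t$, and integers $t',k'$ with $tt'+kk'=1$. Forms with $Q(1,0)=n_1$ and $Q(t,k)=n_2$ exist only if $l=(n_2-n_1t^2)/k$ is an integer. They are then
$$Q=(n_1,\ lt'+ks,\ lk'-ts),\qquad s\in\mathbb Z.$$
With $b=2n_1t+t'(n_2-n_1t^2)+k^2s$, one has $b^2-4n_1n_2=k^2D_Q$.

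Expand $\iota(D_Q)$ in additive characters of $(n_1,l,s)$ modulo $q$, at a cost of at most $q^3$. Detect the integrality of $l$ by additive characters modulo $k$, at no cost. We are left with sums
$$\sum_{n_1,n_2,s}\alpha_1(n_1)\alpha_2(n_2)\,e(\theta_1n_1+\theta_2n_2+\theta s)\,\Phi\Big(\frac{n_1}{R_1},\frac{n_2}{R_2},\frac bR\Big).\tag{7}$$
Here
$$\Phi(x,y,z)=\psi_0(x)\psi_0(y)\,\Omega(T(4xy-z^2)),\qquad T=\frac{R^2}{k^2X},$$
and $\psi_0\in C_c^\infty(0,\infty)$ is fixed and equals $1$ on $[1,10]$. The function $\Phi$ vanishes unless $T\gg1$. We claim that
$$\iint|\widehat\Phi(\xi_1,\xi_2,\xi_3)|\,d\xi_1d\xi_2\ll T^{-1/2}(1+|\xi_3|/T)^{-2}.\tag{8}$$

Split $\Phi$ into $O(\sqrt T)$ pieces using the factors $\phi(\sqrt Tz/(2x)-i)^2$, $i\in\mathbb Z$. For a nonzero piece, $v=i/\sqrt T$ is bounded. Substitute
$$z=2vx+z'/\sqrt T,\qquad y=v^2x+vz'/\sqrt T+y'/T.$$
Then $T(4xy-z^2)=4xy'-z'^2$, and the cutoff becomes $\phi(z'/(2x))^2$. In the variables $(x,y',z')$, the piece has bounded support and bounded derivatives of every order. Its Fourier transform is therefore
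$$\ll T^{-3/2}\,(1+|\xi_1+v^2\xi_2+2v\xi_3|)^{-2}\Big(1+\frac{|\xi_3+v\xi_2|}{\sqrt T}+\frac{|\xi_2|}T\Big)^{-4}.$$

The last bracket is $\gg1+|\xi_3|/T$. Moreover, either $T\asymp1$ or $|v|\asymp1$, because $y\asymp1$ on the support. In both cases, integration in $\xi_1,\xi_2$ gives $O(T^{-1}(1+|\xi_3|/T)^{-2})$. Summing the pieces proves (8).

Now apply Poisson summation to $s$ in (7), and Fourier inversion to the first two variables of $\Phi$. The third frequency is $hR/k^2$ with $h\in\mathbb Z-\theta$. All the resulting phases are linear in $n_1$ and $n_2$, so these two sums separate. By (8), the sum (7) is
$$\ll\|\alpha_1\|_*\|\alpha_2\|_*\,\frac R{k^2\sqrt T}\sum_{h\in\mathbb Z-\theta}\Big(1+\frac{|h|X}R\Big)^{-2}\ll\|\alpha_1\|_*\|\alpha_2\|_*\,\frac{\sqrt X}k\Big(1+\frac RX\Big).$$
Finally sum over $t<k\ll R/\sqrt X$. ∎

### 4.2. A random model.

For $p>p_0$, put $x(p)=\rho_\chi(p)$ if $p$ splits, and $x(p)=0$ otherwise. Extend $x$ completely multiplicatively to $\mathcal A$. A *polynomial of length $B$* is a sum
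$$M=\sum_{b\in\mathcal A,\ b\le B}m(b)x(b),\qquad|m(b)|\le1,$$
whose coefficients do not depend on $D$ or $\chi$.

Take independent random variables $\sigma_p,\theta_p$ for $p>p_0$. The angle $\theta_p$ is uniform, and $\sigma_p$ is the Legendre symbol of a uniform residue modulo $p$. Define a multiplicative function by
$$\boldsymbol\rho(p^k)=\begin{cases}2\cos k\theta_p&\text{if }\sigma_p=1,\\0&\text{if }\sigma_p=-1,\\e^{ik\theta_p}&\text{if }\sigma_p=0,\end{cases}\qquad(k\ge1)$$
and put $\mathbf x(p)=\sigma_p\boldsymbol\rho(p)$. Boldface indicates that $\rho_\chi,x$ have been replaced by $\boldsymbol\rho,\mathbf x$.

We write $\mathbf E$ for expectation and $\mathbf E_\sigma$ for expectation given $\sigma$. The $\boldsymbol\rho(n)$ are orthogonal for $\mathbf E_\sigma$ and orthonormal for $\mathbf E$.

**Lemma 2.** *There is an absolute $C\ge1$ with the following property. If $M$ has length $B$, and $g\in C^1$ vanishes on $(-\infty,y_*)$, then*
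$$\|S(g)M\|^2\ll\mathbf E|\mathbf S(g)\mathbf M|^2+B^C\|g\|_{C^1}^2(e^{-y_*}+e^{-2y_*}).$$

*Proof.* Normalise $\|g\|_{C^1}=1$ and put $A=Xe^{-y_*}$.

*Expansion.* For any integer $D$, let $\iota_b(D)$ be the indicator of the condition that $(D/p)=1$ for all $p\mid b$. The identity $2\cos k\theta\cdot2\cos\theta=2\cos(k+1)\theta+2\cos(k-1)\theta$ gives
$$\rho_\chi(a)x(b)=\iota_b(D)\sum_{u\mid b^2}\kappa_b\big((a,b^2),u\big)\,\rho_\chi(au/b).\tag{9}$$
Here $0\le\kappa_b\le b$, the $\kappa_b$ do not depend on $D$ or $\chi$, and they vanish unless $au/b$ is an integer. The same identity holds in the model.

Thus $S(g)M=\sum_nc_D(n)\rho_\chi(n)$, where $c_D$ is a combination of $B^{O(1)}$ sequences $\iota_b(D)\alpha$ with coefficients at most $B$ in size. Each $\alpha$ has the form
$$\alpha(au/b)=\frac{\lambda(a)}{\sqrt a}\,g\Big(\log\frac Xa\Big)1_{a\in\mathcal A,\ (a,b^2)=d}.$$
This defines $c_D$ for every integer $D$.

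By orthogonality of characters, and then by positivity,
$$X\|S(g)M\|^2\le\sum_{[Q]}\frac{\Omega(-D_Q/X)}{|\mathrm{Aut}\,Q|}\Big|\sum_{\pm v\text{ primitive}}c_{D_Q}(Q(v))\Big|^2.$$
The sum runs over all classes of positive definite integral forms, and $\mathrm{Aut}\,Q$ is the stabiliser in $\mathrm{PSL}_2(\mathbb Z)$. This group acts freely on triples $(Q,\pm v,\pm v')$. Opening the square therefore gives an unweighted sum over their orbits, and we may take $v=(1,0)$.

*The terms $v'\ne\pm v$.* Each orbit has a unique representative with $v'=(t,k)$ and $0\le t<k$. Split each $\alpha$ by the factors $\phi(\log a-i)^2$. The conditions on $a$ have period $O(B^2)$, so (4) shows that each piece has $\|\cdot\|_*\ll B^2$. Apply Lemma 1 with $\iota=\iota_b\iota_{b'}$. The sums over the scales $R_1,R_2\ll AB$ are geometric, and the total is $O(B^{O(1)}(A+A^2/X))$.

*The terms $v'=\pm v$.* These contribute at most
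$$\sum_{D\in\mathbb Z}\Omega(-D/X)\sum_n|c_D(n)|^2\varrho_D(n),\qquad\varrho_D(n)=\#\{\beta\bmod n:\beta^2\equiv D\}.$$
Given $(D/p)=1,-1,0$, the mean of $\varrho_D(p^k)$ is $2,0,1$ respectively. This agrees with $\mathbf E_\sigma|\boldsymbol\rho(p^k)|^2$.

The function $\iota_b(D)\iota_{b'}(D)\varrho_D(n)$ is nonnegative, has period $bb'n$, and has mean at most $1$. Its sum against $\Omega(-D/X)$ is thus $X\int\Omega$ times its mean, up to $O(bb'n)$. The main terms add up to $X(\int\Omega)\,\mathbf E|\mathbf S(g)\mathbf M|^2$. By (2), the errors add up to $O(B^{O(1)}A)$. ∎

### 4.3. Variable weights.

**Lemma 3.** *Let $\beta<1$. Let $V$ be a smooth function, possibly depending on $(D,\chi)$, with $|V^{(k)}(y)|\le\min(e^{\beta y},e^{2y})$ for $0\le k\le3$. Then $\|S(V)\|\ll_\beta1$ if $\beta<0$, and $\|S(V)\|\ll_\beta X^\beta$ if $\beta>0$.*

*Proof.* Put $g_{n,t}(y)=\phi(y-n)e^{ity}$. Fourier inversion of $V(y)\phi(y-n)$ gives
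$$|S(V)|\ll\sum_{n\le\log X+1}\min(e^{\beta n},e^{2n})\int\frac{|S(g_{n,t})|}{(1+|t|)^3}\,dt.$$
Lemma 2 with $M=1$, together with (2), gives $\|S(g_{n,t})\|\ll(1+|t|)(1+e^{-n})$. Now apply Minkowski's inequality. ∎

*Proof of Proposition 2.* Using the lines $\operatorname{Re}u=\varepsilon$ and $\operatorname{Re}u=2$ in (5), we get $W^{(k)}(y)\ll_\varepsilon\min(e^{\varepsilon y},e^{2y})$ for $k\le3$. Apply Lemma 3. ∎

## 5. Proof of Proposition 1.

### 5.1. The mollifiers.

Let $\ell_0$ be a large absolute integer. For $j\ge0$ put
$$y_j=2^{-j}\delta\log X,\quad\ell_j=\ell_0+j,\quad z_j=\exp\frac{y_j}{20C\ell_j},\quad Z_j=\log\max(z_j,p_0).$$
Define $J$ by $1\le y_J<2$. Then $z_J<p_0$, and $y_j/\ell_j\ll Z_j\ll y_j$ for $j\le J$.

Let $I_i$ be the set of primes $p>p_0$ in $(z_{i+1},z_i]$. Since $z_{i+1}\ge z_i^{1/4}$, the sum $\sum_{I_i}1/p$ is absolutely bounded. Define
$$P_i=\sum_{p\in I_i}\frac{\lambda(p)x(p)}{\sqrt p},\qquad\mathcal E_i=\sum_{k\le\ell_i}\frac{(-P_i/5)^k}{k!},\qquad M_j=\prod_{j\le i<J}\mathcal E_i^5,\qquad\Pi_j=\prod_{i<j}\mathcal E_i^2.$$
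Thus $M_J=1$ and $|M_0|^{2/5}=|M_j|^{2/5}\Pi_j$.

The coefficients of $M_j$ and $\Pi_j$ are majorised by those of $\exp(\sum2x(p)/\sqrt p)$. So $M_j$ is a polynomial of length $B_j=e^{y_j/(2C)}$, and $\Pi_j$ is a polynomial of length $B_0$.

Fix a smooth $\omega$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $y_{-1}=\log X$, put
$$\omega_j(y)=\omega(y/y_j)-\omega(y/y_{j-1}),\qquad A_j=S(y\,\omega_j),\qquad A_j'=S(\omega_j)\qquad(0\le j\le J).$$
We take $Y=A_0M_0$, and define $c_D(n)$ by (9). These coefficients are supported on $n\le X^{1-\delta}B_0\le X^{1-\delta/2}$.

### 5.2. Computations in the model.

Put $\xi_p=\lambda(p)\mathbf x(p)/\sqrt p$ and
$$\Psi_p(u)=\sum_{k\ge0}\frac{\lambda(p^k)\boldsymbol\rho(p^k)}{p^{k(1/2+u)}},\qquad\Psi_{I_i}=\prod_{p\in I_i}\Psi_p,\qquad\Theta_j(u)=\mathbf M_j\prod_{j\le i<J}\Psi_{I_i}(u).$$

Let $p\in I_i$ and $|\operatorname{Re}u|\le1/\log z_i$, and write $v=p^{-u}$. If $\sigma_p=1$, then $\mathbf E_\sigma\xi_p^2=2\nu_p$, and Taylor expansion gives
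$$\begin{aligned}
\mathbf E_\sigma\big(\Psi_p(u)e^{-\xi_p}\big)&=1+\nu_p(1-2v)+O(p^{-3/2}),\\
\mathbf E_\sigma\big|\Psi_p(u)e^{-\xi_p}\big|^2&=1+2\nu_p(|v|^2-4\operatorname{Re}v+2)+O(p^{-3/2}),\\
\mathbf E_\sigma e^{-4\xi_p/5}&=1+\tfrac{16}{25}\nu_p+O(p^{-3/2}).
\end{aligned}\tag{10}$$
If $\sigma_p\ne1$, all three expectations equal $1$, except that the second is $1+O(1/p)$ when $\sigma_p=0$. These constants are absolute.

Now consider the three block expectations
$$F_i(u)=\mathbf E_\sigma\big(\Psi_{I_i}(u)\boldsymbol{\mathcal E}_i^5\big),\qquad\mathbf E_\sigma\big|\Psi_{I_i}(u)\boldsymbol{\mathcal E}_i^5\big|^2,\qquad\mathbf E_\sigma\boldsymbol{\mathcal E}_i^4.$$
*Each equals the product over $I_i$ of the corresponding local expectations, times $1+O(2^{-\ell_i})$, with an absolute constant.*

Indeed, for $k\le10$, the tail of the exponential series gives
$$|\boldsymbol{\mathcal E}_i^k-e^{-k\mathbf P_i/5}|\ll2^{-\ell_i}e^{3|\mathbf P_i|}.$$
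By independence and $\sum_{I_i}1/p\ll1$, both $\mathbf E_\sigma e^{6|\mathbf P_i|}$ and $\mathbf E_\sigma|\Psi_{I_i}(u)|^4$ are bounded. So truncation causes an additive error $O(2^{-\ell_i})$, while the products have modulus $\asymp1$. We choose $\ell_0$ so that the relative errors are at most $1/2$.

Average over $\sigma$ and multiply the blocks. The second and third local expectations become
$$1+\nu_p(3-4\cos(t\log p))\quad(u=it)\qquad\text{and}\qquad1+\tfrac8{25}\nu_p,$$
up to $O(p^{-3/2})$. We have $\nu_p\le4/p$ and
$$\sum_{p\le z}\frac{1-\cos(t\log p)}p\le2\log(1+|t|\log z)+O(1).$$
Hence (2) yields
$$\mathbf E|\Theta_j(it)|^2\ll Z_j^{-1}(1+|t|Z_j)^{32},\qquad\mathbf E\,\boldsymbol\Pi_j^2\ll(Z_0/Z_j)^{8/25}.\tag{11}$$

### 5.3. Second moments.

Let $g$ be smooth and compactly supported. Factor $a\in\mathcal A$ as $a_1a_2$, where $a_1$ is composed of primes $\le z_j$ and $a_2$ of primes $>z_j$. Put
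$$G(y)=\mathbf M_j\sum_{a_1}\frac{\lambda(a_1)\boldsymbol\rho(a_1)}{\sqrt{a_1}}\,g(y-\log a_1).$$
With $\hat g(t)=\int g(y)e^{-ity}dy$, we have $\widehat G(t)=\hat g(t)\Theta_j(it)$. Independence and orthonormality give
$$\mathbf E|\mathbf S(g)\mathbf M_j|^2=\sum_{a_2}\frac{\lambda(a_2)^2}{a_2}\,\mathbf E\Big|G\Big(\log\frac X{a_2}\Big)\Big|^2.$$

By (3), the weights $\lambda(a_2)^2/a_2$ have total mass $O(1)$ when $\log a_2$ ranges over an interval of length $Z_j$. On such an interval,
$$\sup|G|^2\ll Z_j^{-1}\int|G|^2+Z_j\int|G'|^2.$$
Sum over the intervals, and use Plancherel's formula and (11). This gives
$$\mathbf E|\mathbf S(g)\mathbf M_j|^2\ll Z_j^{-2}\int|\hat g(t)|^2(1+|t|Z_j)^{34}dt\ll Z_j^{-2}\int\big(|g|^2+Z_j^{34}|g^{(17)}|^2\big).$$

For $g=y^k\omega_j$ with $k\in\{0,1\}$, this is $O(y_{j-1}^{2k+1}Z_j^{-2})$. The error term in Lemma 2 is $O(y_{j-1}^2e^{-y_j/2})$. We conclude that $\|Y\|\ll\delta^{-1/2}\Delta$, which is (i), and that
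$$\|A_jM_j\|\ll\ell_j2^{-j/2}\delta\Delta\quad(j\ge1),\qquad\|A'_jM_j\|\ll_\delta\ell_j\quad(j\ge0).\tag{12}$$

Finally, choose $g$ supported near $\log X$ so that $S(g)=1$. Lemma 2 and (11) then give
$$\|\Pi_j\|\ll(2^j\ell_j)^{4/25}.\tag{13}$$

### 5.4. The first coefficients.

Take $\sigma_p=\chi_D(p)$. If $n\le z_0$, then by (9) only $z_0$-smooth integers $a\le nB_0$ contribute to $c_D(n)$. For these $a$, one has $\omega_0(\log(X/a))=1$. Thus $c_D(n)$ is the coefficient of $\boldsymbol\rho(n)$ in
$$\widetilde Y=\frac d{du}\big[X^u\Theta_0(u)\big]_{u=0}.$$

We have $F_i(0)\asymp1$, and $F_i'(0)\ll\log z_i$ by Cauchy's formula. Hence, with absolute constants,
$$c_D(1)=(\log X+O(Z_0))\prod_{i<J}F_i(0)\asymp\log X\,\exp\Big(-\sum_{\substack{p_0<p\le z_0\\\chi_D(p)=1}}\nu_p\Big).\tag{14}$$

Let $\Xi_D=\sum_{1/\delta<p\le z_0}\chi_D(p)\nu_p$. Extending to all integers $D$ and opening the square gives $\|\Xi_D\|^2\ll\delta+z_0^2/X\ll\delta$. Define $\mathcal G$ by the conditions
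$$|\Xi_D|\le1,\qquad K_D\le C_\delta,\qquad L(1,\chi_D)\ge1/C_\delta.$$
By (6) and (L), a large enough $C_\delta$ excludes only $O(\delta X)$ discriminants. For $D\in\mathcal G$, (2) bounds the sum in (14) by
$$\tfrac12\log Z_0+\tfrac12\log\log\tfrac1\delta+O(1).$$
Since $Z_0\asymp\delta\log X$, this proves (ii).

For (iv), write $x(p)=\chi(\mathfrak p)+\chi(\bar{\mathfrak p})$ at split primes and expand $Y$ over ideals $\mathfrak n$. The coefficient of $\chi(\mathfrak n)$ is $O(X^\varepsilon(\mathrm N\mathfrak n)^{-1/2})$ by the divisor bound. Summing over $\mathfrak n=d\mathfrak a$ gives the first assertion.

For the second assertion, let $X^\gamma=z_j$. Averaging $\widetilde Y$ over the $\theta_p$ with $p>z_j$ gives
$$\widetilde Y_j=\Big(\prod_{i<j}F_i(0)\Big)\big(\mathcal L_j\,\Theta_j(0)+\Theta_j'(0)\big),$$
where $\mathcal L_j=\log X+O(Z_0)$ is deterministic. The number of primitive ideals of norm $n$ is at most $\mathbf E_\sigma|\boldsymbol\rho(n)|^2$. By Bessel's inequality, the sum in (iv) is therefore at most the variance of $\widetilde Y_j$.

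Put $\vartheta=\mathbf E_\sigma\Theta_j(0)$. At $u=0$, the second line of (10) equals the square of the first, up to $O(p^{-3/2})$. So, for $s_D\le1$,
$$\mathbf E_\sigma|\Theta_j(0)|^2=\vartheta^2\big(1+O(s_D+2^{-j})\big).$$
For $|u|\le1/Z_j$, the second line of (10) differs from its value at $0$ by $O(\frac{\log p}{pZ_j}+p^{-3/2})$. Hence $\mathbf E_\sigma|\Theta_j(u)|^2\ll\vartheta^2$, and Cauchy's formula gives $\mathbf E_\sigma|\Theta_j'(0)|^2\ll Z_j^2\vartheta^2$.

As $Z_j\le2^{-j}\log X$, comparison with (14) bounds the variance by $O((s_D+2^{-j})c_D(1)^2)$. All these constants are absolute, so (iv) follows.

### 5.5. Characters with vanishing derivative.

Write
$$W(y)=(H(0)y+H'(0))\,\omega(y/y_J)+V(y).$$
Cauchy's formula gives $H'(0)\ll K_D$. Moving the contour in (5) to $\operatorname{Re}u=-1/10$ for $y\ge0$, we find
$$V^{(k)}(y)\ll K_D\min(e^{-y/10},e^{2y})\qquad(k\le3).$$
So $\|S(V/K_D)\|\ll1$ by Lemma 3.

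For $y\le\log X$ we have $\sum_j\omega_j(y)=\omega(y/y_J)$. If $D\in\mathcal G$ and $\chi\in\mathcal Z_D$, then $S(W)=0$. Dividing by $H(0)$ gives $|A_0|\le\sum_{j=0}^JT_j$, where, for some constant $C'_\delta$,
$$T_j=1_{j\ge1}|A_j|+C'_\delta\big(|A'_j|+1_{j=J}|S(V/K_D)|\big).$$
By (12) and $M_J=1$,
$$\|T_jM_j\|\ll\ell_j2^{-j/2}\delta\Delta+O_\delta(\ell_j).$$

For these pairs $(D,\chi)$, subadditivity of $t^{2/5}$ gives
$$|Y|\le|Y|^{3/5}\sum_{j\le J}|T_jM_0|^{2/5}=|Y|^{3/5}\sum_{j\le J}|T_jM_j|^{2/5}\,\Pi_j.$$
Apply Hölder's inequality with $\frac3{10}+\frac15+\frac12=1$. By (i) and (13),
$$\begin{aligned}
\frac1X\sum_{D\in\mathcal G}\mathbb E_\chi(|Y|1_{\mathcal Z_D})&\le\|Y\|^{3/5}\sum_{j\le J}\|T_jM_j\|^{2/5}\|\Pi_j\|\\
&\ll\delta^{1/10}\Delta\sum_{j\ge0}\ell_j2^{-j/25}+O_\delta\big(\Delta^{3/5}J\,2^{4J/25}\big).
\end{aligned}$$
Since $2^J\le\log X$, the last term is $O_\delta(\Delta(\log X)^{-1/25}\log\log X)=o(\Delta)$. This proves (iii) and completes the proof of Proposition 1. ∎

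## 6. Appendix: individual discriminants.

We prove Theorem 4. Put $X=|D|$ and $\mathcal L=\log X$. Let $\lambda_K(\mathfrak n)$ be the normalised coefficients of $L(s,E/K)$. The functional equation gives
$$G(\mathcal C):=\tfrac12\mathbb E_\chi\big(L'(\tfrac12,E\times\chi)\bar\chi(\mathcal C)\big)=\sum_{\mathfrak n\in\mathcal C}\frac{\lambda_K(\mathfrak n)}{\sqrt{\mathrm N\mathfrak n}}\,V_0\Big(\frac{\mathrm N\mathfrak n}{q_D}\Big),$$
where
$$V_0(x)=\frac1{2\pi i}\int_{(2)}\Gamma(1+u)^2x^{-u}\frac{du}{u^2}\ll\frac{\log(2+1/x)}{(1+x)^2}.$$
Write $\mathfrak n=d\mathfrak a$ with $\mathfrak a$ primitive.

### 6.1. Ideals with $\mathrm N\mathfrak a\ge\sqrt X/2$.

Let $g_d$ be the multiplicative function with $g_d(p)=|\lambda(p)|/2$ for $p\nmid dN$, and with value $1$ at all other prime powers. Then
$$|\lambda_K(d\mathfrak a)|\le\tau(d)^2(g_d*g_d)(\mathrm N\mathfrak a)\le2\tau(d)^2\sum_{l\mid\mathrm N\mathfrak a,\ l\le\sqrt{\mathrm N\mathfrak a}}g_d(l).$$
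The first inequality is checked prime by prime. It uses $|\lambda(p^2)|\le2+\lambda(p)^2/4$ and $|\lambda(p^k)|\le k-1+|\lambda(p)|$.

The mean of $|\lambda(p)|$ is $8/(3\pi)$ by the Sato–Tate theorem [BGHT], or $2/\pi$ if $E$ has complex multiplication. Both numbers are below $0.85$. There are at most $\tau(l)$ primitive ideals of norm $l$, and (F3) counts their cofactors. Hence
$$\sum_{\mathfrak a\in\mathcal C,\ \mathrm N\mathfrak a\le t}|\lambda_K(d\mathfrak a)|\ll\tau(d)^2\sum_{l\le\sqrt t}g_d(l)\tau(l)\Big(1+\frac t{l\sqrt X}\Big)\ll\tau(d)^3(\log t)^{0.85}\Big(\sqrt t+\frac t{\sqrt X}\Big).$$

Landreau's inequality [La] states that $\tau(n)\ll\sum_{l\mid n,\ l\le n^{1/4}}\tau(l)^4$. Used in the same way, it bounds this sum by $O(\tau(d)^2\mathcal L^{32}(t^{1/4}+t/\sqrt X))$ for $t\le X$.

Use the second bound on dyadic ranges with $t\le X\mathcal L^{-100}$, and the first on the others. The ideals with $\mathrm N\mathfrak a\ge\sqrt X/2$ then contribute
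$$\ll\mathcal L^{0.85}(\log\mathcal L)^{O(1)}=o(\mathcal L^{6/7})\tag{15}$$
to $G(\mathcal C)$, uniformly in $\mathcal C$.

### 6.2. The remaining ideal.

By (F2), at most one $\mathfrak a$ remains. For the principal class it is $(1)$, and
$$\sum_d\frac{\lambda_K((d))}{d^{1+2u}}=\frac{L^*(1+2u,\chi_D)\,L^*(1+2u,\mathrm{Sym}^2f)}{\zeta^*(2+4u)}\prod_{p\le p_0}U_p(u).$$
Here $U_p(u)$ is the mean of the local factor $L_p(\frac12+u,E\times\chi_p)$ over the unramified characters of $K_p^\times/\mathbb Q_p^\times$. So $U_p(0)$ is positive and $\asymp1$.

Move the contour to $\operatorname{Re}u=-1/5$, where Burgess's bound gives an error $O(X^{-1/20+\varepsilon})$. The residue at $0$ is
$$\asymp L(1,\chi_D)\Big(\mathcal L+2\frac{L'}L(1,\chi_D)+O(1)\Big).$$
The bracket is $\gg\mathcal L$ by [T, §5.1]. With (15) and our hypothesis on $L(1,\chi_D)$, this gives $G(1)\gg\mathcal L^{6/7}$.

Call a class *short* if it contains an ideal of norm at most $\mathcal L^{20}$. In any other class, the remaining $\mathfrak a$ contributes $O(\mathcal L^5\tau(\mathrm N\mathfrak a)/\sqrt{\mathrm N\mathfrak a})=O(1)$. Thus $G(\mathcal C)=o(G(1))$ uniformly over the classes that are not short.

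### 6.3. A character of large order.

Let $\Gamma$ be a cyclic subgroup of $\mathrm{Cl}_D$ containing $s$ short classes. Consider the squares of their least ideals, modulo rational ideals. They form a set of at least $s/2$ elements in a torsion-free abelian group. Its $k$-fold product set therefore has more than $k(s/2-1)$ elements.

For $k=\lfloor\mathcal L/(100\log\mathcal L)\rfloor$, these products lie in distinct classes by (F2). Hence $s\le2+2|\Gamma|/k$.

By §2.3, there is a probability measure $\mu$ on characters proportional to $L'(\frac12,E\times\chi)$, and $|G(\mathcal C)|\le G(1)$. So, uniformly in $\Gamma$,
$$\mu\{\chi:\chi|_\Gamma=1\}=\frac1{|\Gamma|}\sum_{\mathcal C\in\Gamma}\frac{G(\mathcal C)}{G(1)}\le\frac2{|\Gamma|}+o(1).$$

Fix a cyclic subgroup $\Gamma_0$ of order $e_D$, and apply this to its subgroups of prime power order. The $\mu$-mean of $\log|\Gamma_0\cap\ker\chi|$ is at most
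$$\sum_{p^k\mid e_D}\Big(\frac2{p^k}+o(1)\Big)\log p\le\frac\varepsilon2\log e_D+O_\varepsilon(1).$$
Some $\chi$ with nonzero derivative therefore has order $\gg e_D^{1-\varepsilon/2}$. It occurs in $E(H_D)\otimes\mathbb C$, and so do all its Galois conjugates. There are $\gg e_D^{1-\varepsilon}$ of them. ∎
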